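\documentclass[reqno, 10pt]{amsart}
\usepackage[top=4cm, bottom=3cm, left=2.8cm, right=2.8cm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hit}{hit}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Condensation of Fermion Pairs in the Dilute Attractive Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Spin-$\frac12$ fermions on $\Z^3$ with nearest neighbor hopping and a strong on-site attraction bind into pairs, which form a dilute Bose gas at low density. We prove that this gas condenses. For a fixed low density and a fixed, sufficiently strong attraction, the grand canonical Gibbs state on a torus of side $L$ satisfies
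$$\liminf_{L\to\infty}\frac1{L^6}\sum_{x,y}\langle c^*_{x\uparrow}c^*_{x\downarrow}c_{y\downarrow}c_{y\uparrow}\rangle>0$$
at all sufficiently low temperatures, including zero.
\end{abstract}

\maketitle

\section{Introduction}

The leading term $4\pi a\rho$ in the energy per particle of a dilute Bose gas was established by Dyson \cite{D} and by Lieb and Yngvason \cite{LY}. Lee and Yin \cite{LeY} reduced the relative error of the lower bound to $\rho^{1/3}|\log\rho|^3$, and the Lee--Huang--Yang correction is now known as well \cite{YY,FoS,BB}. The physical picture behind these formulas is that the gas condenses. Condensation in the thermodynamic limit was proved only recently, in \cite{O1,O2}, by arguments that rely on the positivity and the locality of the bosonic path integral.

Real atoms, like Cooper pairs, are bound states of fermions. Their condensation means off-diagonal long range order of a fermionic system \cite{Y}. The standard model for this phenomenon is the attractive Hubbard model, whose pairs are expected to form a condensed dilute Bose gas at strong coupling and low density \cite{NS}. Pairing is understood within the class of quasi-free states \cite{BLS,HS}. For true equilibrium states, long range order is known in special situations, for instance on lattices with unequal sublattices \cite{L,SQ}, or with flux $\pi$ and an explicit pair hopping term \cite{Ko}, where the method of \cite{DLS} applies. It is absent at positive temperature in dimensions one and two \cite{KT}. To our knowledge it has not been proved for the Hubbard model on $\Z^3$ for any choice of parameters.

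We prove it in the regime of a dilute gas of pairs; see Theorem \ref{main}. The difficulty is that pairs exchange their constituents. This produces negative weights in the path integral, at a rate which is small per unit volume but does not vanish in the thermodynamic limit. Our method has two main ingredients.
\begin{itemize}
\item We expand the attraction into measurements of the occupation numbers. The weights are then squares of determinants, a form of Lieb's spin reflection positivity \cite{L}. They are positive but nonlocal. The fact that pair correlations are bounded by one turns out to be a Wegner estimate for these determinants, and multiscale analysis \cite{FS2,DK} restores locality outside a sparse set.
\item We reconnect a few world lines in each cube and obtain a model of bounded integer flows. Adding uniform noise turns these into real flows, for which a unit current between distant points has a bounded cost.
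\end{itemize}
Reconnecting world lines in a frozen background, and deriving joint bounds for bad cubes from localized free energy comparisons, are ideas used for bosons in \cite{O1,O2}. The passage to real flows is in the spirit of \cite{FS1}, and the two-sided shift at the end is as in \cite{Pf}. We do not use the results of these papers.

Section 2 contains the theorem, four key lemmas, and the deduction of the theorem from them. The lemmas are proved in Sections 3 to 6.

\section{Main result and key lemmas}

\subsection{The model and the main result}
Let $\Lambda=(\Z/L\Z)^3$. Let $b_x=c_{x\downarrow}c_{x\uparrow}$ and $n_x=b_x^*b_x$. Let $q_x$ be the projection onto single occupancy of $x$, so that $N=\sum_x(q_x+2n_x)$ is the number of fermions. The Hamiltonian, including the chemical potential, is
\begin{equation}\label{H}
H=-t\sum_{\langle xy\rangle,\sigma}(c^*_{x\sigma}c_{y\sigma}+c^*_{y\sigma}c_{x\sigma})-U\sum_xn_x+t^2N,\qquad U=2t^2-12+\mu .
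\end{equation}
Thus $t$ measures the coupling $U/t\approx2t$, the unit of energy is approximately $2t^2/U$, and $\mu$ is the chemical potential of the pairs, measured from the limiting bottom of their band. We write $Z=\Tr e^{-\beta H}$ and $\langle\cdot\rangle=Z^{-1}\Tr(\cdot\,e^{-\beta H})$, with traces over Fock space.

\begin{thm}\label{main}
There are $c,C,\mu_0>0$ with the following property. For each $\mu\in(0,\mu_0)$ there are $t_0$ and $L_0$ such that, for all $t\ge t_0$, $L\ge L_0$ and $\beta\ge\mu^{-4}$,
\begin{equation}
c\mu\le\frac{\langle N\rangle}{L^3}\le C\mu,\qquad\frac1{L^6}\sum_{x,y\in\Lambda}\langle b_x^*b_y\rangle\ge c\mu^3 .
\end{equation}
\end{thm}

The bound is uniform in $\beta$, so it holds at zero temperature too. For even $L$, the substitution $c_{x\downarrow}\to(-1)^xc^*_{x\downarrow}$ turns it into transverse N\'eel order for the half filled repulsive Hubbard model in a magnetic field slightly below saturation. We note that $t_0$ depends on $\mu$, and that the powers $\mu^3$ and $\mu^{-4}$ are not expected to be optimal.

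\subsection{Notations}
Constants $c,C$ are absolute. We use an integer $\kappa$ and the scales
\begin{equation}
\xi=\mu^{-1/2},\quad\ell=\lceil K_1\xi\rceil,\quad\tau=K_2/\log\xi,\quad T=\tau\xi^2,\quad\delta=\tau^{1/3},\quad I=[-4T,6T].
\end{equation}
The numbers $M_0,K_1,K_2,R$ are large absolute constants, fixed in this order. Then $\kappa$ is taken large, $\mu$ small depending on $\kappa$, and $t,L$ large depending on both. The symbol $o(1)$ refers to $t\to\infty$ at fixed $\kappa,\mu$, uniformly in everything else.

\begin{defn}
A random family of lattice balls with radii in $\{1,2,4,\dots\}$ is \emph{rare} if, for every $\Gamma>0$, the following holds once the parameters are chosen as above. For every $r$ and any $m$ centers at mutual distance greater than $2r$, the probability that all $m$ balls of radius $r$ belong to the family is at most $(2r)^{-\Gamma m}$.
\end{defn}
Events indexed by vertices or edges are regarded as balls of radius one. Rarity is preserved by finite unions and by multiplying radii by a constant. By passing to a subset, it suffices to check it for centers at distance greater than $Cr$.

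\emph{Records.} Identify Fock space with $\mathcal F\otimes\mathcal F$, one factor for each spin, so that $b_x=c_x\otimes c_x$. Let $P^1_x=c_x^*c_x$ and $P^0_x=c_xc_x^*$, and let $K$ be the second quantization of the adjacency matrix $\mathsf A$. Then
$$H=-t(K\otimes1+1\otimes K)+t^2L^3-\sum_x\big(t^2P^0_x\otimes P^0_x+(t^2-12+\mu)P^1_x\otimes P^1_x\big).$$
A \emph{record} $\omega$ is a finite sequence of \emph{marks} $O_1,\dots,O_n$ at times $s_1<\dots<s_n$ on the circle of length $\beta$. A mark is a \emph{measurement} $P^0_x,P^1_x$ or a \emph{source} $c_x,c_x^*$. We require equally many sources of the two kinds. Put
$$A(\omega)=\Tr_{\mathcal F}\big[e^{(\beta-s_n)tK}O_n\cdots O_1e^{s_1tK}\big],\qquad\W(\omega)=e^{-t^2\beta L^3}(t^2)^{\#P^0}(t^2-12+\mu)^{\#P^1}A(\omega)^2 .$$
By the Dyson expansion, $\W/Z$ defines a probability measure $\PP$ on records without sources. If we prescribe sources and integrate $\W/Z$ over the measurements, we obtain the time ordered correlation of the corresponding operators $b_x,b_x^*$. By H\"older's inequality for traces,
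\begin{equation}\label{one}
0\le\Big\langle\mathcal T\prod_ib_{x_i}(s_i)\,b^*_{y_i}(s_i')\Big\rangle\le1 .
\end{equation}

The marks at a site cut its time circle into \emph{gaps}. Each mark fixes the occupation number just before and just after it, so a gap has an initial and a final value. The gap is \emph{steady} if they agree. A \emph{window} of the bond $xy$ is a nonempty intersection $w$ of a gap at $x$ with a gap at $y$. The two gaps form a \emph{jump} from $x$ to $y$ if their values are $1\to0$ and $0\to1$, respectively.

Divide the time circle into $\lfloor\beta\rfloor$ equal intervals. A \emph{cell} is the product of a site and such an interval. Let $B(z,r)$ be the set of cells within sup-distance $r$ of the cell $z$.

\begin{defn}
A cell at the site $x$ is \emph{regular} if the following hold, sources being disregarded in (R1) and (R2).
\begin{enumerate}[(R1)]
\item Every gap meeting it has length at most $t^{-19/10}$.
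\item For each subinterval $J$ of the cell and each bond at $x$, the numbers $t^{-2}\#\{\text{marks in }\{x\}\times J\}$ and $\int_Jt^2|w(s)|\,ds$ differ from $|J|$ by at most $t^{-1/2}$. Here $w(s)$ is the window containing $s$.
\item Every unsteady gap meeting it belongs to a jump with $|w|\ge t^{-21/10}$. The two gaps of this jump are bounded by measurements, and no third unsteady gap lies within distance $1$ in space and $t^{-1/4}$ in time of them.
\end{enumerate}
\end{defn}

In a regular region a record is a system of hard core world \emph{lines}. For a bond whose cells over $I$ are regular, the map $s\mapsto\int_0^st^2|w(s')|ds'$ is within $O(Tt^{-1/2})$ of the identity on $I$. It sends $w$ to an interval of length $t^2|w|^2$. We give a jump with window $w$ a uniformly random time in that interval, and use these times to regard lines as paths. The density of the weight with respect to these times is
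$$\widetilde\W=\W\Big/\prod_{\rm jumps}t^2|w|^2 .$$
Conversely, the lines and the measurement times determine the record in such a region.

\subsection{Strategy of the proof}
The proof has four steps.

\begin{enumerate}
\item We remove a \emph{frozen set} $\mathsf F(\omega)$ of cells, containing the irregular ones. A site is \emph{quiet} if its cells over $I$ have distance at least $3M_0$ from $\mathsf F$. A \emph{modification} of $\omega$ is a record which has the same measurement times, differs from $\omega$ only at quiet sites during $I$, has at most ten sources per site, and keeps all regular cells regular. Let
$$\mathcal S=\int\big((6-\mu)\mathcal N(s)+2\mathcal N_2(s)\big)ds,$$
where $\mathcal N$ counts lines and $\mathcal N_2$ counts adjacent pairs of lines. This is the action of a repulsive lattice Bose gas. Only local differences of $\mathcal S$ will occur.

\begin{lem}\label{bose}
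One can assign to each record a family of balls with union $\mathsf F(\omega)$, which is rare under $\PP$ and is unchanged by modifications. Let $S$ be a set of quiet sites of diameter at most $10R\ell$. If two modifications $\omega_1,\omega_2$ of $\omega$ differ only in $S\times I$, then
\begin{equation}\label{ratio}
\widetilde\W(\omega_2)/\widetilde\W(\omega_1)=\exp\big(\mathcal S(\omega_1)-\mathcal S(\omega_2)+\phi\big),\qquad\phi=o(1).
\end{equation}
For a second such pair, agreeing with the first within distance $r$ of $S\times I$, the value of $\phi$ differs by at most $o(1)e^{-r^{1/4}}$.
\end{lem}

\item We bound the density of pairs in a way that tolerates external fields.

\begin{lem}\label{density}
Let $0\le W_x\le\mu/2$ and $0\le h_x\le\mu^{3/2}$. In the Gibbs state of $H+\sum W_xn_x-\sum h_x(b_x+b_x^*)$ with $\beta\ge\mu^{-4}$, we have $\langle q_x\rangle\le Ct^{-2}$ and $\langle n_x\rangle\le C\mu$ for all $x$. If $h=0$, then $\sum_{x\in B}\langle n_x\rangle\ge c\mu\ell^3$ for every cube $B$ of side $\ell$.
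\end{lem}

\item Let $Q\subset\Z^3$ be a cube of side $\lfloor L/2\ell\rfloor$. Its vertices $v$ label adjacent cubes $B_v\subset\Lambda$ of side $\ell$. Orient its edges from even to odd vertices. Fix an even vertex $u$ and an odd vertex $u'$ in the concentric cube twenty times smaller, and put $p=\mathbf 1_u-\mathbf 1_{u'}$.

A \emph{flow model} is a pair of random variables $(\zeta,k)$ of the following kind. The variable $\zeta$ determines a set of \emph{free} edges, real numbers $a_e$, and a function $d_\zeta$ on $Q$. For $p'\in\{0,\pm p\}$ put
$$Z_\zeta(p')=\sum_{k:\ {\rm div}\,k=d_\zeta+p'}\ \prod_{e\ {\rm free}}e^{a_ek_e},$$
where $k_e\in\{0,\dots,2\kappa\}$ on free edges and $k_e=0$ elsewhere. Given $\zeta$, the law of $k$ is proportional to the terms of $Z_\zeta(0)$.

\begin{lem}\label{reduction}
There is a flow model with the following properties, uniformly in $u,u'$.
\begin{enumerate}[(a)]
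\item The edges that are not free are covered by a rare family of balls determined by $\zeta$. The events $\{e\text{ free},\ k_e\notin[2\sqrt\kappa,2\kappa-2\sqrt\kappa]\}$ are rare.
\item With $s=\frac12$ and $s'=2T-\frac12$,
\begin{equation}\label{red}
\E\frac{Z_\zeta(p)+Z_\zeta(-p)}{Z_\zeta(0)}\le C\sum_{x\in B_u,\,y\in B_{u'}}\big\langle b_y(s')b_x^*(s)+b_y^*(s')b_x(s)\big\rangle .
\end{equation}
\end{enumerate}
\end{lem}

\item We bound the left side of \eqref{red} from below.

\begin{lem}\label{flow}
For a flow model with property {\rm(a)}, the left side of \eqref{red} is at least $1/3$ once the parameters are chosen as in Section 2.2.
\end{lem}
\end{enumerate}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
The density bounds follow from Lemma \ref{density} and translation invariance. Let $b=\sum_xb_x$. Sum \eqref{red} over $u,u'$ and use Lemma \ref{flow} and the positivity in \eqref{one}. This gives
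$$\langle b(s')b^*(s)\rangle+\langle b^*(s')b(s)\rangle\ge c(L/\ell)^6 .$$
Both terms are convex functions of $s'-s\in[0,\beta]$, so each is at most $\max\{\langle b^*b\rangle,\langle bb^*\rangle\}\le\langle b^*b\rangle+L^3$. Since $\ell^{-6}\ge c\mu^3$, the theorem follows.
\end{proof}

\section{Comparison with a Bose gas}

In this section we prove Lemma \ref{bose}.

\subsection{Irregular cells}
Call a cell \emph{crowded} if it meets more than $\log t$ unsteady gaps.

\begin{lem}\label{irr}
There is $\epsilon=o(1)$ such that any $m$ given cells are all irregular or crowded with probability at most $\epsilon^m$.
\end{lem}

\begin{proof}
We may assume that the cells are at mutual distance greater than $22$. In the boxes $B(z,10)$ around them, expand the on-site terms into measurements. Expand the hopping of both spins on all bonds touching a box into single hops, and specify the initial occupation numbers of each box.

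For a fixed history, what remains is the trace of operators of norm at most one, interleaved with semigroups of operators $H_i$. Here $H_i$ is $H$ without the terms involving the $m_i$ sites that lie in boxes during the $i$th time interval. Compressing $H$ to states in which these sites are empty gives $\Tr e^{-\beta H_i}\le4^{m_i}Z$. By H\"older's inequality the trace is at most $C^mZ$ in absolute value.

It remains to show that the bad histories of a single box have total weight $o(1)$. Each hop has weight $t$. The measurements are dominated by a Poisson process of rate $t^2$, which has to avoid singly occupied sites. Call a maximal time interval during which some site of the box is singly occupied an excursion. Every hop changes the parity of its endpoints, so it belongs to an excursion. An excursion with $n$ hops and a given starting time has weight at most $(Ct)^nt^{-2(n-1)}$.Hence the total weight is bounded. Moreover, up to weight $o(1)$, there are at most $\log t$ excursions with hops, they avoid the initial and final times, they are $t^{-1/5}$ apart, and each has exactly two hops and a duration between $t^{-21/10}$ and $t^{-2}\log t$. Up to weight $o(1)$, excursions without hops, which touch the initial or final time, are also shorter than $t^{-2}\log t$. In the interior of the box an excursion with two hops either moves a pair across a bond or changes nothing. For such a history, (R1) and (R2) fail with probability $o(1)$, since the Poisson fluctuations in (R2) are $O(t^{-1})$. If they hold, the unsteady gaps come exactly from the moves of pairs, and each window of a jump contains its excursion. This gives (R3).
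\end{proof}

\subsection{Resonances}
For a record $\omega$, let $\D=\partial_s-t\mathsf A$. It acts on antiperiodic functions $\psi_x(s)$ that are $H^1$ on each gap, vanish at the beginning of each gap with initial value $0$, and vanish at the end of each gap with final value $1$.

We claim that $A(\omega)\ne0$ if and only if $\D$ is injective. In that case $G=\D^{-1}$ exists, and
\begin{equation}\label{wick}
A(\omega\cup\{c\text{ at }z_i,\ c^*\text{ at }z_i'\}_{i\le n})=\pm A(\omega)\det[G(z_i,z_j')]
\end{equation}
for space-time points $z_i,z_i'$. Indeed, write $P^1=c^*c$ and $P^0=cc^*$, and let $y_i$ and $y_j'$ be the positions of all factors $c$ and $c^*$. Wick's theorem gives $A=\pm Z_0\det[g(y_i,y_j')]$, where $Z_0$ and $g$ are the free partition function and Green function. The solutions of $\D\psi=f$ are the functions $gf+\sum\alpha_jg(\cdot,y_j')$ that vanish at all $y_i$. Thus $\pm A$ is the determinant of the finite linear system for $(\psi(0),\alpha)$, and \eqref{wick} is the Schur complement formula. By continuity these statements hold for any bounded time dependent hopping matrix.

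For a ball $B$ of cells let $\mathcal K(B)=\sup\|\psi\|_2/\|\D\psi\|_2$, the supremum being over $\psi$ supported in $B$. It depends only on the record in $B$.

\begin{lem}\label{wegner}
For disjoint balls $B_i$ we have $\E\prod_i\mathcal K(B_i)^2\le\prod_iC|B_i|^2$.
\end{lem}

\begin{proof}
Let $\psi_i$ be supported in $B_i$. Then $f_i=\D\psi_i$ is supported in the ball $B_i^+$ with radius larger by one, and
$$\prod_i\|\psi_i\|_2^2=\det[\langle\psi_i,Gf_j\rangle]=\int\prod_i\overline{\psi_i(z_i)}f_i(z_i')\,\det[G(z_i,z_j')] .$$
By the Schwarz inequality, $\prod\mathcal K(B_i)^2$ is at most the integral of $|\det G|^2$ over $z_i,z_i'\in B_i^+$. By \eqref{wick} and \eqref{one}, $\E|\det G|^2\le1$.
\end{proof}

\subsection{The frozen set and decay of the Green function}
In a regular region write $\D=\D_0-K'$, where $\D_0$ retains, besides $\partial_s$, only the hop from $x$ to $y$ during the window of each jump from $x$ to $y$. Then $\D_0$ is block diagonal, and its inverse $G_0$ is explicit. On a steady gap it equals $1(s>s')$ if the value is $0$, and $-1(s<s')$ if the value is $1$. On a jump we have to solve
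$$\psi_x'=f_x,\qquad\psi_y'-t1_w\psi_x=f_y,$$
with no condition on $\psi_x$ and with $\psi_y=0$ at both ends. All entries of $G_0$ are bounded by one, except for the \emph{large entry} $G_0(x,s;y,s')=-1/(t|w|)$, which is bounded by $t^{11/10}$.

Each factor $K'$, integrated over a gap, contributes $Ct^{-9/10}$. By (R3) and the definition of $\D_0$, a single factor $K'$ never connects two large entries, nor a large entry to itself. Hence $(G_0K')^2$ is locally $O(t^{-7/10})$ in the supremum norm. Let $\|\psi\|_z$ be the $L^2$ norm on the cell $z$. If $B(z,M_0)$ is regular and $\D\psi=0$ there, iterating $\psi=G_0K'\psi$ gives
\begin{equation}\label{local}
\sup_z|\psi|\le t^{-M_0/20}\max_{z'\in B(z,M_0)}\|\psi\|_{z'} .
\end{equation}

Put $M_{j+1}=M_j^{3/2}$. A cell $z$ is \emph{$0$-singular} if $B(z,M_0)$ contains an irregular cell. It is \emph{$(j+1)$-singular} if $B(z,M_{j+1})$ contains either two $j$-singular cells at distance greater than $5M_j$, or a $j$-singular cell $z'$ with
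\begin{equation}\label{res}
\mathcal K(B(z',6M_j))>t^{M_j^{1/4}} .
\end{equation}
The set $\mathsf F$ is the union of the balls $B(z,M_{j+1})$ over all $j$ and all $j$-singular $z$, with radii rounded up to powers of two. Condition \eqref{res} is consulted only inside $\mathsf F$. By induction on $j$, a modification has the same singular cells.

To see that the balls are rare, unfold the definition. A $j$-singular cell has a witness, consisting of disjoint irregular cells and balls satisfying \eqref{res}, all inside $B(z,2M_j)$. Give an irregular cell the weight $\sqrt\epsilon$, and a ball of level $i$ the weight $CM_i^4t^{-M_i^{1/4}}$. By Lemmas \ref{irr} and \ref{wegner} and the Schwarz inequality, disjoint witnesses occur simultaneously with probability at most the product of their weights. The total weight $p_j$ of all witnesses for one cell satisfies
$$p_0=o(1),\qquad p_{j+1}\le CM_j^{12}p_j^2+CM_j^{10}t^{-M_j^{1/4}} .$$
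For any $\Gamma\ge30$ and large $t$, induction gives $p_j\le M_j^{-\Gamma}$. This proves rarity.

\begin{lem}\label{decay}
If $z$ is not $j$-singular and $\D\psi=0$ on $B(z,M_j)$, then $\|\psi\|_z\le t^{-\sqrt{M_j}}\max_{z'\in B(z,M_j)}\|\psi\|_{z'}$.
\end{lem}

\begin{proof}
For $j=0$ use \eqref{local}. Suppose the claim holds for $j$, let $z$ not be $(j+1)$-singular, and let $z'\in B(z,M_{j+1}-8M_j)$. If $z'$ is $j$-singular, cut $\psi$ off at the boundary of $B(z',6M_j)$. Since \eqref{res} fails, $\|\psi\|_{z'}$ is at most $CM_j^2t^{1+M_j^{1/4}}$ times the maximum over the cells next to this boundary. These cells are not $j$-singular. So, whether or not $z'$ is $j$-singular,
$$\|\psi\|_{z'}\le t^{-\sqrt{M_j}/2}\max_{z''\in B(z',8M_j)}\|\psi\|_{z''} .$$
Iterate this $\lfloor\sqrt{M_j}/8\rfloor$ times, and use $M_j/20\ge\sqrt{M_{j+1}}$.
\end{proof}

\subsection{Proof of Lemma \ref{bose}}
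Only the assertions about $\phi$ remain. Let $K'_S$ be the part of $K'$ within distance $3$ of $S\times I$. Replace $K'$ by $K'_\theta=K'-(1-\theta)K'_S$, where $0\le\theta\le1$. This affects neither \eqref{local} nor \eqref{res} inside $\mathsf F$. So Lemma \ref{decay} holds for every $\theta$ and every modification.

Let $z\notin\mathsf F$. A cell within distance $M_{j+1}$ of $z$ is not $j$-singular. Applying Lemma \ref{decay} where $\|\psi\|_{z'}$ is maximal shows that $\D$ is injective, so the amplitude $A_\theta$ never vanishes. Next let $\psi=G(\cdot\,;y,s')$ with $(y,s')\in z$. For the same reason, the maximum of $\|\psi\|_{z'}$ cannot be attained at a distance in $(M_j,M_{j+1}]$ from $z$. It is therefore attained within distance $M_0$, and there the expansion in $G_0K'_\theta$ gives
\begin{equation}\label{Gbound}
\max_{z'}\|\psi\|_{z'}\le Ct^2 .
\end{equation}

We have $\partial_\theta\log|A_\theta|=-\Tr K'_SG$. Expand $G$ in powers of $G_0K'_\theta$ up to order $M_0/4$. The remainder contributes $o(1)$ by \eqref{Gbound}. A cell meets at most $Ct^{1/4}$ jumps, so the terms containing a jump block contribute $O(t^{1/4-7/10})$ per cell. The remaining terms with three or more hops contribute $O(t^{1-18/10})$ per cell. The terms with two hops give $\theta t^2|w|^2$ for each window between two steady gaps with different values. By (R2),
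$$\log\frac{A_1^2}{A_0^2}=\int\sum_{\langle xy\rangle}1\big(\text{exactly one of $x,y$ is occupied}\big)\,ds+o(1),$$
the sum and the integral extending over the region of $K'_S$.

At $\theta=0$ all blocks in which $\omega_1$ and $\omega_2$ differ are decoupled from the rest. Hence $|A_0|$ is the product of $t|w|$ over their jumps and a factor common to both records. Finally, (R2) shows that the factor $(1-(12-\mu)t^{-2})^{\#P^1}$ contributes $-(12-\mu)\int\mathcal N\,ds+o(1)$ to the logarithm. The number of bonds with exactly one occupied end is $6\mathcal N-2\mathcal N_2$, so \eqref{ratio} follows.

The value of $\phi$ depends on distant parts of the record only through $\Tr K'_SG$. If two records agree within distance $r\ge10M_0$ of $S\times I$, the difference of the corresponding functions $\psi$ solves $\D\psi=0$ there. By \eqref{local}, Lemma \ref{decay} and \eqref{Gbound}, it is at most $Ct^{2-(r/2)^{1/3}}$ in the region of $K'_S$. Together with $\phi=o(1)$, this proves the last assertion. \qed

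\section{Density estimates}

\begin{proof}[Proof of Lemma \ref{density}]
A quantum channel acting on a set $B$ of sites lowers the entropy by at most $C|B|$. By the Gibbs variational principle it lowers the energy by at most $C|B|\mu^4$. Apply this to the channel that empties the site $x$. Every hop at $x$ changes $q_x$, so $t^2\langle q_x\rangle\le Ct\langle q_x\rangle^{1/2}+C$. Thus $\langle q_x\rangle\le Ct^{-2}$.

\emph{Reduction to bosons.} Put
$$H_0=\sum_{\langle xy\rangle}(n_x+n_y-b_x^*b_y-b_y^*b_x+2n_xn_y)+\sum_x\big((W_x-\mu)n_x-h_x(b_x+b_x^*)\big).$$
Let $\mathcal E$ be a product of single site channels on a set $B$ of diameter at most $\ell$, which act on the empty and paired states and leave singly occupied states alone. We claim that
\begin{equation}\label{stab}
\langle H_0-\mathcal E^*H_0\rangle\le C|B|\mu^4+o(1).
\end{equation}
Write the hopping on a neighborhood of $B$ as $-t(K^++K^0+K^-)$, where the three terms change $\sum q_x$ by $2,0,-2$. Conjugate with $e^X$, where $X=(K^--K^+)/2t$; this is the usual strong coupling transformation \cite{DFF}. The terms of the new Hamiltonian that meet $B$ are, up to $o(1)$ in norm, $t^2\sum q_x-tK^0$ and bounded local terms. The compression of the latter to $\{q=0\}$ consists of the on-site terms and $-\frac12K^-K^+$, and so agrees with $H_0$. The rotated state still satisfies $\langle q_x\rangle=O(t^{-2})$. The channel does not change $q_x$, and $t\langle K^0\rangle=o(1)$ before and after it. This proves \eqref{stab}. Up to errors $o(1)$, we may now treat the $b_x$ as hard core bosons.

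\emph{Localization.} For $0\le\chi\le1$, amplitude damping acts by $b_x\to\chi_xb_x$ and $n_x\to\chi_x^2n_x$. Let $E_\chi$ be the expectation of $H_0$ after this channel. Let $B$ be a cube of side $\ell$, $B'$ the concentric cube of half the side, and $N_B=\sum_B\langle n_x\rangle$. Take $\chi^2+\eta^2=1$ with $\eta=1$ on $B'$, with $\eta$ supported in the interior of $B$, and with gradients at most $C/\ell$. Since $1-\chi_x\chi_y-\eta_x\eta_y\le C\ell^{-2}$ for neighbors, and $\chi_x^2\chi_y^2+\eta_x^2\eta_y^2\le1$,
\begin{equation}\label{ims}
\langle H_0\rangle\ge E_\chi+E_\eta-C\mu N_B-C\mu^{-1}\sum_Bh_x^2-o(1).
\end{equation}

\emph{Lower bound.} Let $h=0$. Damp with $\chi$, and in the interior of $B'$ prepare the product state with factors $(1-\varphi_x^2)^{1/2}|0\rangle+\varphi_x|1\rangle$. Here $\varphi$ is a smooth bump whose height is a small multiple of $\sqrt\mu$. This changes the energy from $E_\chi$ by at most $\sum(C|\nabla\varphi|^2+C\varphi^4-\mu\varphi^2/2)$, which is at most $-c\mu^2|B|$ for large $K_1$. Since $E_\eta\ge-\mu N_B$, \eqref{stab} and \eqref{ims} give $N_B\ge c\mu|B|$.

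\emph{Upper bound.} By \eqref{stab} and \eqref{ims}, $E_\eta\le C\mu(N_B+\mu|B|)$. Effective resistances in a three dimensional cube are bounded. So a function on a cube of side $s$ that vanishes somewhere satisfies $\sum|f|^2\le Cs^3\sum|\nabla f|^2$. Divide space into such cubes, and apply this to each boson that is not alone in its cube. The kinetic energy in $E_\eta$ is then at least $cs^{-3}(N_{B'}-C|B|s^{-3})$. Choose $B$ so that $N_{B'}$ is maximal, whence $N_B\le CN_{B'}$. Taking $s^{-3}$ to be a large multiple of $\mu$, we obtain $N_{B'}\le C\mu|B|$.

Finally, use \eqref{stab} for damping at one site, with $\chi_x^2=1-\mu^2$. With $g_x=\langle n_x\rangle^{1/2}$ this gives $g_x(-\Delta g)_x\le\mu g_x^2+\mu^{3/2}g_x+C\mu^2$. Hence $\bar g=\max\{g,\sqrt\mu\}$ satisfies $-\Delta\bar g\le C\mu\bar g$. It follows that $\bar g\le Ce^{\xi^2\Delta}\bar g\le C\sqrt\mu$, by the bound on $N_{B'}$.
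\end{proof}

\section{Reconnection method}

In this section we prove Lemma \ref{reduction}.

\subsection{Estimates on lines}
Let $\lambda$ be the measure of simple random walk with rate one per neighbor, started from counting measure. Two paths \emph{touch} if at some time they are equal or adjacent. By \eqref{ratio}, inserting a line segment $\gamma$ of duration $s$ multiplies the weight by at most $e^{\mu s+o(1)}\lambda(d\gamma)$, with equality if $\gamma$ touches no other line.

For measures $\alpha,\alpha'$ on paths, let $\hit(\alpha,\alpha')$ be the $\alpha\otimes\alpha'$-measure of touching pairs. We identify a path with its point mass. A first contact occurs initially or at a jump, and $\lambda$ is stationary. Hence, if $\gamma$ has duration $s$ and $n$ jumps,
\begin{equation}\label{hit}
\hit(\gamma,\lambda)\le C(1+s+n).
\end{equation}

A vertex $v$ is \emph{insulated} if all sites within $3R\ell$ of $B_v$ are quiet. By Lemma \ref{bose}, the other vertices are covered by a rare family of balls in $Q$; the factors depending on $\mu$ in the union bound are absorbed by taking $t$ large. A line is \emph{near} $v$ if it comes within $20\ell$ of $B_v$ during $[-3T,5T]$. An insulated vertex is \emph{calm} if the lines near it stay within $R\ell$ of $B_v$ during this time.

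\begin{lem}\label{lines}
\begin{enumerate}[(a)]
\item The events that $v$ is insulated but not calm are rare.
\item Let $\mathcal A$ be a set of vertices at mutual distance greater than $10R$. For $v\in\mathcal A$ let $F_v\ge0$ be a function of $m_v\in\{1,2\}$ paths on $[-T,3T]$ that stay within $R\ell$ of $B_v$. Then
$$\E\prod_{v\in\mathcal A}\Big(1(v\text{ calm})\sum_{\text{distinct lines near }v}F_v\Big)\le\prod_{v\in\mathcal A}(C\mu)^{m_v}\int F_v\,d\lambda^{\otimes m_v}.$$
\item The events that $v$ is calm and fewer than $c\xi$ lines visit $B_v$ during $[0,T]$ are rare.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $v$ is insulated but not calm, some line segment between two jumps stays within $R\ell+1$ of $B_v$ and has displacement at least $(R-21)\ell$. Extend it by the time $t^{-1/4}/2$ at both ends and delete it. This leaves two sources and is a modification. Do this at all vertices of $\mathcal A$, and use \eqref{ratio} and \eqref{one}. Summing over starting points and integrating over the times of the first and last jumps, we bound the joint probability by $(C(R\ell)^3T^2e^{-cR^2/\tau})^{|\mathcal A|}$. This is at most $\xi^{-|\mathcal A|}$ for large $R$.

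(b) Let $n=\sum m_v$. Cut each of the $n$ lines at a time in $[-3T,-2T]$ and at a time in $[4T,5T]$, and delete the part in between. For at least a third of the times in each interval, the cut is $t^{-1/4}/4$ away from the jumps of the line, and the result is a modification. Average over the cut times, and integrate over the deleted parts outside $[-T,3T]$. The density of the $n$ paths with respect to $\lambda^{\otimes n}$ is then at most
$$C^n\Big\langle\mathcal T\prod_ib(h_i)\,b^*(h_i')\Big\rangle,\qquad b(h)=\sum_x\int h(x,s)b_x(s)\,ds .$$
Here $h_i(x,s)=T^{-1}e^{|s+T|\Delta}(x,x_i)1_{[-3T,-2T]}(s)$, where $x_i$ is the initial point of the $i$th path, and $h_i'$ is the analogue for its final point.

Put $h=\mu^{-1/2}\sum_i(h_i+h_i')$. Then $h\le C\mu^{-1/2}T^{-5/2}\le\mu^{3/2}$. Let $Z(h(s))$ be the partition function with the time independent field $h(\cdot,s)$. All terms of the Dyson expansion in $h$ are nonnegative by \eqref{one}. Hence, by H\"older's inequality and Lemma \ref{density},
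$$\mu^{-n}\Big\langle\mathcal T\prod_ib(h_i)b^*(h_i')\Big\rangle\le\big\langle\mathcal Te^{b(h)+b^*(h)}\big\rangle\le\exp\int\frac{ds}\beta\log\frac{Z(h(s))}Z\le\exp\Big(C\sqrt\mu\sum_x\int h\,ds\Big)\le e^{Cn}.$$

(c) Multiply the weight of each mark $P^1$ in $\bigcup_{\mathcal A}B_v\times[0,T]$ by $1-\frac\mu2(t^2-12+\mu)^{-1}$. This amounts to switching on $W=\mu/2$ there. By H\"older's inequality and Lemma \ref{density}, the expectation of the product of these factors is at most $e^{-c'\tau\xi|\mathcal A|}$. By (R2), the product is at least $e^{-c\tau\xi|\mathcal A|}$ if the event occurs at all $v\in\mathcal A$. Take $c=c'/2$, and note that $\tau\xi\to\infty$.
\end{proof}

\subsection{Lines that can be reconnected}
Let $e=(v,v')$ with $v$ even. A \emph{bridge} is $\lambda$ conditioned on its endpoints and on staying within $5\ell$ of $B_v$. For endpoints within $2\ell$ of $B_v$ and durations in $[T/2,T]$, the conditioning event has measure at least $\xi^{-3}e^{-C/\tau}$, by the Gaussian lower bound for the killed heat kernel. In particular, a bridge has $O(T)$ jumps on average.

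Define a law $\nu_e$ of paths on $[0,2T]$ as follows. The positions at times $0,T,2T$ are independent and uniform in $B_v,B_v,B_{v'}$. The path rests during the first and the last unit of time, and follows bridges otherwise. Then $d\nu_e/d\lambda\le\xi^{-3}e^{C_1/\tau}$. For $x$ in the cube of any vertex, let $\alpha_x$ be the sum, over the edges $e$ at that vertex, of $\nu_e$ conditioned on having the endpoint $x$. The first half of a $\nu_e$-path is independent of its final point, and the second half of its initial point. Hence
\begin{equation}\label{split}
\hit(\nu_e(\cdot\,|\,x,y),\alpha)\le\hit(\alpha_x+\alpha_y,\alpha)
\end{equation}
for every $\alpha$. For a path $\gamma$ put
$$\alpha_\gamma=1(\gamma(0)\text{ is in an even cube})\,\alpha_{\gamma(0)}+1(\gamma(2T)\text{ is in an odd cube})\,\alpha_{\gamma(2T)} .$$
Suppose that a path $\gamma$ on $[-T,3T]$ visits $B_v$ and has diameter at most $\xi$. Its \emph{detour} law $\nu_{e,\gamma}$ is obtained by joining a $\nu_e$-path to $\gamma(-T)$ and $\gamma(3T)$ with bridges. For other paths put $\nu_{e,\gamma}=0$.

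Consider the line segments over $[0,2T]$ that stay within $2R\ell$ of an insulated cube. Color each of them red with probability $\xi^{-3/4}$, independently. Everything else is black. A red segment $\gamma$ receives \emph{type} $e$ with probability $\xi^3e^{-C_1/\tau}\frac{d\nu_e}{d\lambda}(\gamma)$; the $\nu_e$ have disjoint supports. By the heat kernel bound,
\begin{equation}\label{detour}
\lambda\big(d\gamma',\ \text{type }e\ \big|\ \gamma'(-T)=\gamma(-T),\ \gamma'(3T)=\gamma(3T)\big)\ge e^{-C_2/\tau}\nu_{e,\gamma}(d\gamma').
\end{equation}
The constants $C_2\ge C_1$ do not depend on $K_2$. We fix $K_2$ so that $e^{C_2/\tau}\le\xi^{1/8}$.

A site $x$ is \emph{clear} if the paths touching a black line have $\alpha_x$-measure at most $\delta$. A segment of type $e$ is \emph{eligible} if it touches no black line and its endpoints are clear. Let $m_e$ be the number of these segments. Eligibility does not depend on the other red segments.

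For an even calm vertex $v$ define, with sums over the lines near $v$,
\begin{align*}
\Xi_v={}&\sum_\gamma\sum_{{\rm dist}(e,v)\le2}\hit(\nu_e,\gamma)+\sum_{\gamma\ne\gamma'\ {\rm red}}\hit(\gamma+\alpha_\gamma,\gamma'+\alpha_{\gamma'})\\
&+\xi^{-1/4}\sum_{\gamma\ {\rm red}}\Big(1(\diam\gamma>\xi)+\sum_{e\ni v}\sum_{\gamma'\ne\gamma}\hit(\nu_{e,\gamma},\gamma')\Big).
\end{align*}
Apply Lemma \ref{lines}(b), using \eqref{hit} and $\sum_x\alpha_x\le C\xi^{1/8}\lambda$. The three terms contribute
$$C\mu T,\qquad C(\mu\xi^{-3/4})^2\xi^{3+1/8}T,\qquad C(e^{-c/\tau}+\mu T)$$
per vertex, and each of these is at most $C\tau=C\delta^3$. By Markov's inequality, the events that $v$ is calm and $\Xi_v>\delta^2$ are rare.

Call $v$ \emph{typical} if it is calm, $\Xi_v\le\delta^2$, at least $c\xi^{1/4}$ red lines visit $B_v$ during $[0,T]$, and no cell within $3R\ell$ of $B_v\times I$ is crowded. By the above, Lemmas \ref{irr} and \ref{lines}, and the Chernoff bound, the events that $v$ is insulated but not typical are rare.

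Near a typical vertex, windows shorter than $t^{-21/10}$ account for a set of jump times of measure $o(1)$. So do the times within $2t^{-1/4}$ of an existing jump. Therefore:
\begin{equation}\label{generic}
\parbox{0.85\textwidth}{With probability $1-o(1)$, the jumps of finitely many newly sampled bridges obey the length and separation requirements of (R3), among themselves and with the existing jumps.}
\end{equation}

\begin{lem}\label{many}
The events that $v$ is typical and $m_e<\xi^{1/16}$, where $e=(v,v')$, are rare.
\end{lem}

\begin{proof}
Let $E$ be the event that this happens for $n$ given edges at mutual distance greater than $10R$. For each edge choose a red line $\gamma$ near $v$, and sample a red path $\gamma'$, together with its type, from $\lambda$ conditioned to have the endpoints of $\gamma$ at times $-T$ and $3T$. Call the outcome successful if $E$ holds, each $\gamma'$ stays within $5\ell$ of $B_v$, is eligible of type $e$ and touches no line other than $\gamma$, and replacing each $\gamma$ by $\gamma'$ is a modification. Let $\mathcal M$ be the probability of success, summed over the choices of lines.

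On $E$, at least $c\xi^{1/4}/2$ red visitors of $B_v$ satisfy $\diam\gamma\le\xi$ and $\sum_{\gamma''\ne\gamma}\hit(\nu_{e,\gamma},\gamma'')\le\frac14$. By the first term of $\Xi_v$, a $\nu_e$-path has clear endpoints with probability at least $1-2\delta$. So \eqref{detour} and \eqref{generic} give $\mathcal M\ge\PP(E)(c\xi^{1/8})^n$.

Now exchange $\gamma$ and $\gamma'$. Their joint reference measure is symmetric, and the replacement does not increase $\mathcal S$. By \eqref{ratio} the exchange costs at most a factor $2$ per edge. In the new record, $\gamma'$ is one of at most $\xi^{1/16}+1$ eligible lines of type $e$. Hence $\mathcal M\le(4\xi^{1/16})^n$, and $\PP(E)\le(C\xi^{-1/16})^n$.
\end{proof}

\subsection{Proof of Lemma \ref{reduction}}

\emph{Selection.} Treat the edges whose even endpoint is insulated independently. For $0\le k\le2\kappa$, select each ordered $k$-tuple of distinct eligible segments of type $e$ with probability
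$$(2\kappa+1)^{-1}(m_e-k+2\kappa)^{-k}.$$
In this case call $e$ \emph{open} and put $k_e=k$. Each value of $k$ has probability at most $(2\kappa+1)^{-1}$, and $e$ is open with probability at least $1-C\kappa^2/m_e$. All other edges are closed and have $k_e=0$.

Let $X_v$ be the list of the endpoints in $B_v$ of the selected segments, taking the edges at $v$ in a fixed order. To each of $X_u$ and $X_{u'}$ append a \emph{spare} entry, uniform in the cube. For every open edge $e=(v,v')$ and all entries $x\in X_v$, $y\in X_{v'}$, define a path $\gamma_{xy}$. It is the selected segment joining these entries if there is one, and an independent sample from $\nu_e(\cdot\,|\,x,y)$ otherwise.

Let $\sigma$ consist of $\mathsf F$, the measurement times, everything in the record except the selected segments, the colors and types of the other segments, the set of open edges, the lists, and all paths $\gamma_{xy}$. Given $\sigma$, the numbers $k$ determine the record: one deals out each list to the edges in order.

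An open edge is \emph{good} if its paths have the following properties.
\begin{itemize}
\item Their endpoints are clear.
\item They touch no unselected line, and no path, of any edge, with which they share no entry.
\item Their jumps obey (R3), also relative to the jumps of all these lines and paths.
\end{itemize}
This is determined by $\sigma$. Suppose that the even endpoint of an open edge is typical. By \eqref{split}, \eqref{generic} and $\Xi_v\le\delta^2$, the edge fails to be good with conditional probability at most $C\kappa^4\delta$. For the spare entries one uses the first term of $\Xi_v$, and \eqref{hit} with $\nu_e\le\xi^{-3+1/8}\lambda$. These failures are conditionally independent for distant edges.

Call an edge \emph{movable} if all edges at its two endpoints are good. By Lemma \ref{many} and the preceding estimates, the other edges are covered by a rare family of balls determined by $\sigma$. Add the values of $k$ on non-movable edges to $\sigma$. This fixes the selected segments of all edges that are not good.

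\emph{The conditional weights.} A \emph{matching} $\mathfrak m$ is a set of paths of good edges whose entries are distinct and are not used by the fixed segments. It defines a modification of the record. Namely, insert its paths, and put sources at time $\frac12$ or $2T-\frac12$ at the unused ordinary entries and the used spare entries. The paths touch nothing. So $\widetilde\W$ is a constant times $e^{-(6-\mu)(2T-1)|\mathfrak m|+\Psi(\mathfrak m)}$, where $\Psi$ is the sum of the errors $\phi$ in \eqref{ratio} as the paths are inserted edge by edge.

Let $m_e^0$ be the number of unselected eligible segments. Including its color, type and selection, a selected segment $\gamma_{xy}$ of type $e$ has weight
$$e^{a_e}\,\ell^{-6}\,\nu_e(d\gamma_{xy}\,|\,x,y),\qquad e^{a_e}=e^{2\tau}\xi^{-3/4}\xi^3e^{-C_1/\tau}(m_e^0+2\kappa)^{-1},$$
apart from $\Psi$. An unselected path $\gamma_{xy}$ has weight $\nu_e(d\gamma_{xy}\,|\,x,y)$. Changing $k$ on movable edges changes neither the black lines nor any $m_e^0$, and the newly selected paths are eligible. Therefore, given $\sigma$, the law of $k$ is proportional to
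\begin{equation}\label{weights}
e^{\Psi(\mathfrak m(k))}\prod_{e\ {\rm movable}}1(0\le k_e\le2\kappa)\,e^{a_ek_e},
\end{equation}
with the divergence fixed by the lengths of the lists.

\emph{Removing $\Psi$.} Write $\Psi=\sum_e\phi_e(\mathfrak m)$, where $\phi_e$ is the error made when the paths of $e$ are inserted after those of the preceding edges. For dyadic $r$, let $\mathfrak m^r$ be the restriction of $\mathfrak m$ to the edges within distance $r$ of $e$. Telescope $\phi_e(\mathfrak m^r)$ in $r$ and add constants. By Lemma \ref{bose},
$$\Psi(\mathfrak m(k))={\rm const}+\sum_{e,r}\Phi_{e,r}(k),\qquad0\le\Phi_{e,r}\le o(1)e^{-r^{1/4}},$$
where $\Phi_{e,r}$ depends only on $k$ within distance $2r$ of $e$. The same formula holds if the divergence is changed by $\pm p$.

Declare each $(e,r)$ active with probability $1-e^{-\Phi_{e,r}(k)}$, independently. This corresponds to expanding $e^\Phi=1+(e^\Phi-1)$. The balls of radius $2r$ around active pairs are rare. Let $\zeta$ consist of $\sigma$, the active pairs, and the values of $k$ in their balls. The free edges are the movable edges outside these balls. An inactive pair has weight one, so $\zeta$ and the restriction of $k$ to the free edges form a flow model. Property (a) follows, since in the selection each $k_e$ falls within $2\sqrt\kappa$ of the ends of its range with probability at most $C\kappa^{-1/2}$, independently.

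\emph{The sources.} To prove (b), apply the same random operations to records with two sources, and consider their total weight divided by $Z$.

If the divergence is changed by $p$, the spare entries $x,y$ are used. The record then has $c_x^*$ at time $\frac12$ and $c_y$ at time $2T-\frac12$, and it has the same frozen set. Extend the two lines to $[0,2T]$ by letting them rest, and let $x,y$ serve as spare entries. Every term of $\PP(d\zeta)Z_\zeta(p)/Z_\zeta(0)$ arises in this way, different terms from different outcomes. By the computation leading to \eqref{weights}, the weights agree up to a bounded factor.

If the divergence is changed by $-p$, the last ordinary entries $x,y$ of $X_u,X_{u'}$ are unused. The record has $c_x$ at time $\frac12$ and $c_y^*$ at time $2T-\frac12$. Disregard the two short stubs, and append $x,y$ to the lists before the spare entries. The terms of $\PP(d\zeta)Z_\zeta(-p)/Z_\zeta(0)$ arise in the same way, except that they carry an additional factor $\ell^{-6}\le1$. All weights are nonnegative, so summing over $x,y$ gives \eqref{red}. \qed

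\section{Properties of integer flows}

\begin{proof}[Proof of Lemma \ref{flow}]
\emph{Passage to real flows.} Given $\zeta$, attach to each plaquette $P$ of $Q$ an independent variable $\theta_P\in[0,1)$, with density proportional to $\exp(\theta_P(\curl^*a)_P)$. Here $\curl$ maps functions of plaquettes to divergence free flows, and $a_e=0$ on edges that are not free. Put $J=k+\curl\theta$. Then $|J_e-k_e|\le4$, and the joint weight is proportional to $e^{a\cdot J}$.

Choose $g=g_0^4$, where $0\le g_0\le1$ is supported in $(4,2\kappa-4)$, equals one on $[\sqrt\kappa,2\kappa-\sqrt\kappa]$, and satisfies $|g_0'|^2+|g_0''|\le C/\kappa$. Let $V_e$ be independent and uniform on $(0,1)$. \emph{Accept} a free edge if $V_e<g(J_e)$. Since $g(J_e)\le1(0\le k_e\le2\kappa)$, we have $Z_\zeta(p')=\sum_FZ_{\zeta,F}(p')$. Here $F$ is the set of accepted edges, and $Z_{\zeta,F}$ has the factor $g(J_e)$ for $e\in F$ and the factor $1(0\le k_e\le2\kappa)-g(J_e)$ for the other free edges.

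Put $\chi_e=C\kappa^{-1}V_e^{-1/2}$. Since $(\log g)''\ge-C/(\kappa g_0^2)$, an accepted edge satisfies
\begin{equation}\label{convex}
g(J_e+s)\,g(J_e-s)\ge g(J_e)^2e^{-2\chi_es^2}\qquad\text{whenever }\chi_es^2\le1 .
\end{equation}
By (a), the dual faces of all edges outside $F$ lie in balls of a rare family $\mathcal B$, which is determined by $(\zeta,F)$.

\emph{Contracting the balls.} Let $d(x)={\rm dist}(x,\{u,u'\})$. The number of sequences of $m$ lattice points forming a polygon from $u$ or $u'$ of length at most $100r^2m$ is at most $(Cr^6)^m$. By rarity, the following holds with probability at least $3/4$: for every $r$, a polygon from $u$ or $u'$ of length $n$ passes through the centers of at most $n/(100r^2)$ disjoint balls of radius $r$ from $\mathcal B$. Assume this.

Let $\tilde d(x,y)$ be the infimum, over curves from $x$ to $y$, of the length outside $\bigcup\mathcal B$. It can be computed using chains of balls in which nonconsecutive balls are disjoint. For such a chain let $l$ be the total length between the balls, and $s$ the sum of the radii. The polygon from $\{u,u'\}$ through $x$ and the centers has length $n\le d(x)+l+2s$. Treating odd and even balls separately gives $s\le2\sum_rn/(100r)=n/25$. Hence $s\le(d(x)+l)/23$, and
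$$|x-y|\le2\tilde d(x,y)+d(x)/4 .$$
Define $\Theta:\R^3\to\R^3$ by $\Theta_i(x)=\inf_y\{y_i+2\tilde d(x,y)\}$. This map is Lipschitz with constant $C$, is constant on each ball of $\mathcal B$, and satisfies $|\Theta(x)-x|\le d(x)/2$.

\emph{A unit flow.} Take a smooth map $\mathbf n:\R^3\setminus\{u,u'\}\to S^2$ with degrees $1$ and $-1$ at $u$ and $u'$, constant for $|x-u|\ge2|u-u'|$, and with $|\nabla\mathbf n|\le C/d$. It is obtained by rescaling one fixed map. Then $\mathbf n\circ\Theta$ has the same degrees and a gradient bound of the same form. It is constant on each ball of $\mathcal B$ and near the boundary of $Q$.

Let $f_e$ be the integral, over the face dual to $e$, of the pullback by $\mathbf n\circ\Theta$ of the normalized area form. Then
$${\rm div}\,f=p,\qquad|f_e|\le Cd(e)^{-2}.$$
Choose a point of $S^2$ outside the images of all dual edges, and a primitive of the area form on its complement. Let $\vartheta_P$ be the integral of the pullback of this primitive along the edge dual to $P$. By Stokes' theorem $k^0=f-\curl\vartheta$ is integer valued, since $k_e^0$ is the degree of the dual face at the chosen point. If $e\notin F$, then $f_e=k_e^0=0$, and $\vartheta_P=0$ for all $P\ni e$.

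\emph{The shift.} The maps
$$(k,\theta)\mapsto\big(k\pm k^0+\curl\lfloor\theta\pm\vartheta\rfloor,\ \theta\pm\vartheta-\lfloor\theta\pm\vartheta\rfloor\big)$$
preserve the product of counting and Lebesgue measure. They change the divergence by $\pm p$ and send $J$ to $J\pm f$. Outside $F$ they change neither $k_e$ nor $J_e$. By the arithmetic-geometric mean inequality, in which the factors $e^{\pm a\cdot f}$ cancel,
$$\frac{Z_{\zeta,F}(p)+Z_{\zeta,F}(-p)}{Z_{\zeta,F}(0)}\ge2\,\E\Big[\prod_{e\in F}\frac{\sqrt{g(J_e+f_e)g(J_e-f_e)}}{g(J_e)}\ \Big|\ \zeta,F\Big].$$
In three dimensions $\E\sum_e\chi_ed(e)^{-4}\le C/\kappa$. So for large $\kappa$ we have $\sum_e\chi_ef_e^2\le1$ outside an event of probability $1/4$, and then the product is at least $e^{-1}$ by \eqref{convex}. Taking expectations, we find that the left side of \eqref{red} is at least $2e^{-1}(1-\frac14-\frac14)>\frac13$.
\end{proof}

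\end{document}
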